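\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\H{\mathbb H}
\def\A{\mathcal A}\def\I{\mathfrak I}
\def\wt{\widetilde}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\ch}{ch}

\title[Unitarizability for metaplectic covers]{On unitarizability in the case of metaplectic covers of $p$-adic general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the irreducible unitarizable genuine representations of the Kazhdan--Patterson covers of $GL(r,F)$, for every non-archimedean local field $F$ and every degree, wild covers included. We deduce that unitary parabolic induction is irreducible on these covers. We also describe how unitary representations behave under the metaplectic lifting, and treat the other finite covers of $GL(r,F)$ and $SL(r,F)$.
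\end{abstract}

\maketitle

\section{Introduction}

The unitary dual of a $p$-adic general linear group was determined by Tadi\'c \cite{T1}, and that of the double cover of $GL(r,\R)$ by Huang \cite{Hu}. This paper solves the same problem for the metaplectic covers of $p$-adic general linear groups. We first give the answer, and then discuss its history and its proof.

Let $F$ be a non-archimedean local field containing $n$ distinct $n$-th roots of unity. Let $\wt G_r$ be an $n$-fold Kazhdan--Patterson cover of $G_r=GL(r,F)$ \cite{KP1}. We allow $n$ to be divisible by the residual characteristic. A \emph{class} will mean an irreducible genuine representation of some $\wt G_r$, taken up to twisting by the characters $\chi\circ\det$ with $\chi^n=1$. Unitarizability depends only on the class. The metaplectic tensor product and parabolic induction give a product $\pi_1\times\pi_2$ of classes (see Section 2).

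Put $\nu=|\det|_F$. For a unitarizable cuspidal class $\rho$ there is a unique $s_\rho>0$ such that $\nu^{s_\rho}\rho\times\rho$ reduces \cite{KLZ}. Put $\nu_\rho=\nu^{s_\rho}$. For $a,b\geq1$, let $\delta_\rho(a)$ be the unique irreducible subrepresentation of
$$\nu_\rho^{(a-1)/2}\rho\times\nu_\rho^{(a-3)/2}\rho\times\dots\times\nu_\rho^{-(a-1)/2}\rho,$$
and let $u_\rho(a,b)$ be the unique irreducible quotient of
$$\nu_\rho^{(b-1)/2}\delta_\rho(a)\times\nu_\rho^{(b-3)/2}\delta_\rho(a)\times\dots\times\nu_\rho^{-(b-1)/2}\delta_\rho(a).$$
Denote by $B$ the set of all
$$u_\rho(a,b)\qquad\text{and}\qquad \nu_\rho^{t}u_\rho(a,b)\times\nu_\rho^{-t}u_\rho(a,b),\quad 0<t<1/2.$$

\begin{theorem}\label{main}
The map $(\beta_1,\dots,\beta_m)\mapsto\beta_1\times\dots\times\beta_m$ is a bijection from the set of finite multisets in $B$ onto the set of unitarizable classes of the groups $\wt G_r$, $r\geq0$.
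\end{theorem}

\begin{corollary}\label{irr}
A representation of $\wt G_r$ parabolically induced from an irreducible unitarizable genuine representation of a Levi subgroup is irreducible.
\end{corollary}

For $n=1$ the corollary is Bernstein's theorem \cite{Be}, on which the proof in \cite{T1} rests. Bernstein shows that an irreducible unitary representation stays irreducible on the mirabolic subgroup. That fails on covers, where Whittaker models are not unique.

The non-unitary dual of $\wt G_r$ was classified by Kaplan, Lapid and Zou \cite{KLZ}, and we start from their work. When $n$ is prime to the residual characteristic, Hecke algebra descriptions are available, due to Savin \cite{Sa} in the Iwahori-spherical case and to Zou \cite{Zo2} for simple types. Barbasch and Ciubotaru \cite{BC} give conditions under which such descriptions preserve unitarity. We know of no earlier classification of the unitary dual of $\wt G_r$ for general $r$. Our proof uses no types.

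To exclude representations we use the test of \cite{T5}. If $\tau$ and $\gamma$ are unitarizable, then the representation induced from them is semisimple. Its length therefore cannot exceed the number of its irreducible subrepresentations. In \cite{T5}, for classical groups, the length is at least five, and Frobenius reciprocity bounds the second number by four. Here the numbers are two and one.

\begin{proposition}\label{key-intro}
Let $\gamma$ be a Hermitian class supported on one cuspidal line, which is not a product of elements of $B$. Then there is a product $\tau$ of elements of $B$ such that $\tau\times\gamma$ has length at least two and has exactly one irreducible subrepresentation.
\end{proposition}

The test involves only lattices of subrepresentations. It can thus be carried through an equivalence of categories about which nothing unitary is known in advance. The technical part of the paper constructs such an equivalence between the cover and a linear group. It is a local version of the method of Heiermann \cite{He} and Solleveld \cite{So}, who compute endomorphism algebras by intertwining operators.

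Several other ideas are borrowed. Lapid and M\'inguez \cite{LM1} replaced Bernstein's theorem by the irreducibility of a socle. The factorization argument in Section 5 is Tadi\'c's \cite{T1}. The local induction proving that $u_\rho(a,b)$ is unitarizable follows Badulescu \cite{Ba2}. For a recent use of the same test on classical groups, see \cite{AM}.

Kazhdan and Patterson \cite{KP2}, and Flicker and Kazhdan \cite{FK}, lift characters from $G_r$ to $\wt G_r$. Over $\C$ and over $\R$, the lift of an irreducible unitary representation is zero or, up to sign, irreducible and unitary. This is due to Tadi\'c \cite{T3} and to Adams and Huang \cite{AH} respectively. Theorem \ref{lift} is the non-archimedean counterpart. It relies on the description of the lifting of square integrable representations in \cite{FK,Zo1}, which the rest of the paper does not use.

The paper is arranged as follows. Section 2 collects the results that we quote. Section 3 normalizes the intertwining operators, and Section 4 uses them to compare a cuspidal line of the cover with one of the linear groups. Proposition \ref{key-intro} is proved in Section 5, and Theorem \ref{main} in Section 6. Section 7 concerns the lifting. The last section treats the other finite covers.

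\section{Notation and preliminaries}

Fix a faithful character $\epsilon$ of $\mu_n$, and fix the twisting parameter of the covers, the same for all $r$. Representations are smooth and genuine, that is, $\mu_n$ acts by $\epsilon$. For $H\subset G_r$ we write $\wt H$ for its preimage. Induction and Jacquet functors are normalized. Cuspidal support, the geometric lemma, Casselman's pairing and criterion, and the standard intertwining operators are available on covers in their usual form \cite{BJ,Li,KLZ}. We write $\pi^h$ for the complex conjugate of the contragredient of $\pi$.

Let $L=G_{r_1}\times\dots\times G_{r_m}$ be a standard Levi subgroup of $G_r$. The preimage of the $j$-th block is a copy of $\wt G_{r_j}$, but different blocks need not commute. Let $G_r^{(n)}$ be the group of matrices whose determinant is an $n$-th power. The groups $\wt G_{r_j}^{(n)}$ do commute with each other, and they generate an open normal subgroup of finite index in $\wt L$.

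An irreducible representation $\tau$ of $\wt L$ determines classes $\pi_1,\dots,\pi_m$, which we call its \emph{components}. They are characterized by the condition that $\tau$ and $\pi_j$ share an irreducible constituent on $\wt G^{(n)}_{r_j}$. Let $\wt R$ be the free abelian group on all classes. We use the following results of \cite{KLZ}, restated in terms of classes.

\begin{enumerate}
\item[(M1)] Every tuple of classes occurs as a tuple of components. The representation $\tau$ is determined by its components and the character by which the center of $\wt G_r$ acts. Two representations with the same components differ by a twist by $\chi\circ\det$ with $\chi^n=1$. Conjugation by a permutation of the blocks permutes the components.
\item[(M2)] In terms of components, the semisimplifications of parabolic induction and of Jacquet modules between standard Levi subgroups are computed block by block. Put
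$$\pi_1\times\dots\times\pi_m=\Ind_{\wt L}^{\wt G_r}\tau,$$
which is well defined up to a twist as in (M1). This product makes $\wt R$ a commutative and associative ring.
\item[(M3)] For unitarizable cuspidal classes $\rho,\rho'$ and real $x,x'$, the representation $\nu^x\rho\times\nu^{x'}\rho'$ reduces if and only if $\rho=\rho'$ and $|x-x'|=s_\rho$.
\end{enumerate}

Unitarizability of an irreducible representation can be tested on a constituent of its restriction to an open normal subgroup of finite index. Hence
\begin{equation}\label{comp}
\tau\text{ is unitarizable}\iff\text{all its components are unitarizable.}
\end{equation}

Call a class $\pi$ \emph{Hermitian} if $\pi^h=\pi$ as classes. If all components of $\tau$ are Hermitian, then $\tau^h$ is a twist of $\tau$ by a character of finite order. So the center of $\wt G_r$ acts on $\tau$ by a unitary character, and (M1) gives $\tau^h\cong\tau$.

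\begin{lemma}\label{red}
If $\pi_1,\dots,\pi_m$ are Hermitian and $\pi_1\times\dots\times\pi_m$ is irreducible and unitarizable, then every $\pi_j$ is unitarizable.
\end{lemma}

\begin{proof}
A non-zero invariant Hermitian form on $\tau$ induces one on $\Ind\tau$, which is definite by irreducibility. Evaluating it on functions of small support, we see that the form on $\tau$ is definite. Now use \eqref{comp}.
\end{proof}

The sets $X_\rho=\{\nu^x\rho;\,x\in\R\}$, with $\rho$ a unitarizable cuspidal class, are the \emph{cuspidal lines}. They partition the set of cuspidal classes.

\begin{lemma}\label{lines}
A product of classes supported on distinct cuspidal lines is irreducible. Every class is such a product in a unique way. It is unitarizable if and only if its factors are.
\end{lemma}

\begin{proof}
A class $\pi$ embeds in a product of cuspidal classes. By (M2) and (M3), two adjacent factors from different lines can be interchanged. So we can group the factors by lines $X_1,\dots,X_m$, in a prescribed order. The corresponding Jacquet module of $\pi$ then has an irreducible quotient $\tau$ whose $j$-th component is supported on $X_j$, and $\pi\hookrightarrow\Ind\tau$.

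For any irreducible $\tau$ of this kind, the geometric lemma shows that $\tau$ is the only subquotient of this kind in the Jacquet module of $\Ind\tau$, and that it occurs once. Every irreducible subquotient of $\Ind\tau$ contributes one, so $\Ind\tau$ is irreducible and determines $\tau$. By uniqueness, the factors of a Hermitian class are Hermitian. The last claim now follows from Lemma \ref{red} and \eqref{comp}.
\end{proof}

We also need some facts about linear groups. Let $R$ be the Grothendieck ring of the groups $G_r$. It is a polynomial ring in the essentially square integrable representations \cite{Ze}. Write $L(\mathfrak m)$ for the Langlands quotient attached to a multiset $\mathfrak m$ of these. When $n=1$ and $\rho$ is the trivial character of $F^\times$, we write $\delta(a)$, $u(a,b)$ and $B_1$ for $\delta_\rho(a)$, $u_\rho(a,b)$ and the part of $B$ built from them. We put $u(a,0)=u(0,b)=1$.

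\begin{enumerate}
\item[(L1)] Products of elements of $B_1$ are irreducible and Hermitian, and distinct multisets give distinct products \cite{T1}.
\item[(L2)] In $R$ we have \cite{T2}
$$\nu^{1/2}u(a,b)\times\nu^{-1/2}u(a,b)=u(a+1,b)\times u(a-1,b)+u(a,b+1)\times u(a,b-1).$$
\item[(L3)] The representation $L(\mathfrak m+\mathfrak m')$ is a subquotient of $L(\mathfrak m)\times L(\mathfrak m')$, and each $\nu^tu(a,b)$ is a prime element of $R$ \cite{T1}.
\item[(L4)] If $\beta\times\beta$ and $\gamma$ are irreducible, then $\beta\times\gamma$ has exactly one irreducible subrepresentation (\cite{LM2}, following \cite{KKKO}).
\item[(L5)] An irreducible representation is determined by the semisimplification of its minimal non-zero Jacquet modules \cite{Ze}.
\end{enumerate}

\section{On the intertwining operators of $\nu_\rho^{\lambda_1}\rho\times\dots\times\nu_\rho^{\lambda_k}\rho$}

Fix a unitarizable cuspidal class $\rho$ of $\wt G_d$. Let $G=G_{dk}$, let $M=G_d\times\dots\times G_d$, and let $P=MN$ be the standard parabolic subgroup. Choose an irreducible representation $\sigma$ of $\wt M$ all of whose components are $\rho$. It is unitarizable and cuspidal. The group $S_k$ permutes the blocks, and $w\sigma\cong\sigma$ for all $w\in S_k$ by (M1).

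For $\lambda\in\C^k$ put
$$\sigma_\lambda=\sigma\otimes(\nu_\rho^{\lambda_1}\otimes\dots\otimes\nu_\rho^{\lambda_k}),\qquad I(\lambda)=\Ind_{\wt M}^{\wt G}\sigma_\lambda.$$
We realize all $I(\lambda)$ on one space, by restricting functions to the preimage of the standard maximal compact subgroup. For $w\in S_k$ choose a lift $\dot w$ of the permutation matrix and an isomorphism $\theta_w:\dot w\sigma\to\sigma$. The standard operator $J_w(\lambda):I(\lambda)\to I(w\lambda)$ is the meromorphic continuation of
$$(J_w(\lambda)f)(g)=\theta_w\int_{N\cap w\bar Nw^{-1}}f(\dot w^{-1}ug)\,du.$$
When lengths add, $J_{vw}(\lambda)$ is a non-zero constant multiple of $J_v(w\lambda)J_w(\lambda)$.

Let $s_i$ be the simple transpositions, and put $y_i=\lambda_i-\lambda_{i+1}$. Let $L_i\supset M$ be the Levi subgroup in which the blocks $i$ and $i+1$ are merged.

\begin{lemma}\label{ops}
On a neighborhood of $\R^k$ one can multiply each $J_{s_i}$ by a nowhere vanishing holomorphic function of $y_i$ so that the resulting operators $A_i$ have the following properties.
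\begin{enumerate}
\item $y_iA_i(\lambda)$ is holomorphic, and is the identity when $y_i=0$.
\item $A_i(s_i\lambda)A_i(\lambda)=1-y_i^{-2}$.
\item The $A_i$ satisfy the braid relations.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $J_{s_i}$ is induced from an operator $J$ on $\wt L_i$, which depends only on $y=y_i$. Until the last paragraph of the proof, we take induced representations on $\wt L_i$.

We recall the standard properties of $J$ for cuspidal data. On the real line, $J(y)$ is regular for $y\neq0$ and has at most a simple pole at $0$. We have $J(-y)J(y)=j(y)$ for an even scalar function $j$. For real $y\neq0$, $j(y)$ vanishes exactly when the induced representation reduces. If $J$ is regular at $0$, then $J(0)$ is not a scalar.

By (M2) and (M3) the induced representation is irreducible at $y=0$. So $J$ has a pole there, with a non-zero scalar residue, and $j$ has a double pole. For the same reason the real zeros of $j$ are $\pm1$.

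These zeros are simple. Suppose not, and work over $\C[\varepsilon]/(\varepsilon^2)$, with $\lambda_i=-\lambda_{i+1}=(1+\varepsilon)/2$ and the other coordinates zero. The representations induced from $\sigma_\lambda$ and from $\sigma_{s_i\lambda}$ both have Jacquet module $\sigma_\lambda\oplus\sigma_{s_i\lambda}$. Integration over the open cell shows that $J(y)$ is bijective on the summand $\sigma_{s_i\lambda}$, and that $J(-y)$ is bijective on $\sigma_\lambda$. Since $J(y)J(-y)=0$, the image $Y$ of $J(-y)$ has Jacquet module $\sigma_\lambda$.

The representation $Y$ has a unitary central character, and it is square integrable modulo the center by Casselman's criterion. Hence it is semisimple. Each of its irreducible summands is one of the two constituents at $\varepsilon=0$, and so has an irreducible Jacquet module. But $\sigma_\lambda$ is not semisimple over $\C[\varepsilon]/(\varepsilon^2)$. This is a contradiction.

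Thus $j(y)=(1-y^{-2})h(y)^2$, where $h$ is even, holomorphic and nowhere zero near $\R$. The triples $(\wt L_i,\wt M,\sigma)$ are conjugate, so up to a constant $h$ does not depend on $i$. Put $A_i=\pm h(y_i)^{-1}J_{s_i}$. Then (2) holds. It forces the residue to be $\pm1$, and we choose the sign which gives (1).

Both sides of a braid relation are constant multiples of the same $J_w$, divided by the same product of values of $h$. To compare the constants, multiply by the product of the roots involved and put $\lambda=0$. By (1), both sides become the identity.
\end{proof}

\section{Cuspidal lines}

We keep the notation of the previous section. The letter $L$ denotes a standard Levi subgroup with $M\subset L\subset G$, and $W_L\subset S_k$ is generated by the $s_i$ with $L_i\subset L$.

Let $\A=\C[x_1,\dots,x_k]$. The graded Hecke algebra $\H_L$ \cite{Lu} is generated by $\A$ and the group algebra of $W_L$, whose basis we write as $t_w$, subject to
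$$t_{s_i}p-s_i(p)t_{s_i}=\frac{p-s_i(p)}{x_i-x_{i+1}},\qquad p\in\A.$$
It is free over $\A$ with basis $(t_w)$, and the symmetric polynomials are central in it.

Let $V$ be a finite dimensional $\A$-module with real spectrum. Let $(g_1,\dots,g_k)\in M$ act on $V$ by $\prod_i\nu_\rho(g_i)^{x_i}$. The functor $V\mapsto\sigma\otimes V$ is an equivalence onto the category of finite length representations of $\wt M$ whose composition factors are of the form $\sigma_\lambda$ with $\lambda\in\R^k$. Indeed, let $M^0$ be generated by the compact subgroups of $M$. Cuspidal representations are projective on $\wt M^0$, so $\Hom_{\wt M^0}(\sigma,\cdot)$ is exact. The inverse functor is the part of this space on which the lattice $M/M^0$ has positive eigenvalues. This is clear for $\sigma_\lambda$, and follows in general by induction on the length.

Fix an $S_k$-orbit $\Lambda\subset\R^k$. Let $\I\subset\A$ be the ideal generated by the symmetric polynomials vanishing on $\Lambda$. The algebra $\A/\I$ is a finite dimensional complete intersection with spectrum $\Lambda$. In particular it is isomorphic, as an $\A$-module, to its linear dual.

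Let $\pi$ be a finite length representation of $\wt L$ whose composition factors have cuspidal supports $\sigma_\lambda$ with $\lambda\in\Lambda$. Write its Jacquet module for $\wt M$ as $\sigma\otimes V(\pi)$. The functor $V$ is exact, and $V(\pi)\neq0$ if $\pi\neq0$. Let $\mathcal R_L$ be the category of those $\pi$ for which $\I V(\pi)=0$. Put
$$Q_L=\Ind_{\wt M}^{\wt L}(\sigma\otimes\A/\I).$$
Frobenius reciprocity gives
\begin{equation}\label{frob}
\Hom(\pi,Q_L)=\Hom_\A(V(\pi),\A/\I)\cong\big(V(\pi)/\I V(\pi)\big)^*.
\end{equation}

\begin{lemma}\label{end}
We have $\End(Q_L)\cong\H_L/\I\H_L$, and $Q_L$ is an injective cogenerator of $\mathcal R_L$.
\end{lemma}

\begin{proof}
Write $I(\lambda)$ and $A_i$ also for the corresponding objects on $\wt L$. Consider germs along $\Lambda$ of meromorphic sections $\lambda\mapsto f(\lambda)\in I(\lambda)$, each fixed by some open subgroup. Let $x_i$ act as multiplication by $\lambda_i$. For $s_i\in W_L$ put
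$$(\phi_if)(\lambda)=A_i(s_i\lambda)f(s_i\lambda),\qquad t_{s_i}=\phi_i+y_i^{-1}.$$
These operators commute with $\wt L$.

By Lemma \ref{ops}, the operators $r_i=(1-y_i^{-1})^{-1}\phi_i$ satisfy the Coxeter relations, and $r_ip=s_i(p)r_i$. Hence the $t_{s_i}=(1-y_i^{-1})r_i+y_i^{-1}$ satisfy the relations of $\H_L$, since they are the Demazure--Lusztig elements of $\C(x_1,\dots,x_k)\rtimes W_L$. By Lemma \ref{ops}(1) they preserve holomorphic sections. The quotient of the space of holomorphic sections by $\I$ is $Q_L$. We obtain a homomorphism
\begin{equation}\label{hom}
\H_L/\I\H_L\longrightarrow\End(Q_L).
\end{equation}

We show that it is injective. Suppose that $\sum_vp_vt_v$ kills $Q_L$, where each $p_v$ is either zero or outside $\I$. Suppose that some $p_w$ is non-zero, and choose such a $w$ of maximal length.

Let $P_L=P\cap L$. The cell $P_L\backslash P_Lv^{-1}P_L$ has dimension $d^2\ell(v)$. So the point $P_Lw^{-1}$ is not in the closure of this cell if $v\neq w$ and $\ell(v)\leq\ell(w)$. Take a non-zero section $f$, constant in $\lambda$, which is supported on $\wt P_L\dot w^{-1}K$ and fixed by $K$, where $K$ is a small congruence subgroup. Then $(J_v(\lambda)f)(1)=0$ for all those $v$, while $(J_w(\lambda)f)(1)$ is a non-zero vector $\xi$ independent of $\lambda$.

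Now $t_v$ is the product $\phi_v$ of the $\phi_i$ along a reduced word for $v$, plus a combination of shorter $\phi_{v'}$ with rational coefficients. Therefore the value of $\sum_vp_vt_vf$ at $1\in\wt L$ is $p_w\xi$ times an invertible holomorphic function. This forces $p_w\in\I$, a contradiction.

By the geometric lemma,
$$\dim V(Q_L)=|W_L|\dim\A/\I=\dim\H_L/\I\H_L.$$
By \eqref{frob}, $\dim\End(Q_L)=\dim V(Q_L)/\I V(Q_L)$. So \eqref{hom} is bijective and $\I V(Q_L)=0$. Thus $Q_L$ lies in $\mathcal R_L$. Finally, \eqref{frob} shows that $\Hom(\cdot,Q_L)$ is exact and faithful on $\mathcal R_L$.
\end{proof}

By \eqref{frob}, every irreducible representation of $\wt L$ with cuspidal support $\sigma_\lambda$, $\lambda\in\Lambda$, embeds in $Q_L$. So it lies in $\mathcal R_L$.

For a class $\pi$ of $\wt G$ supported on $X_\rho$, let $\ch\pi(\lambda)$ be the number of composition factors of its Jacquet module with components $\nu_\rho^{\lambda_1}\rho,\dots,\nu_\rho^{\lambda_k}\rho$. The same definition applies to linear groups. We denote by $X_1$ the line of the trivial character of $F^\times$.

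\begin{proposition}\label{E}
There is a unique bijection $E$, from the classes supported on $X_\rho$ onto the irreducible representations of linear groups supported on $X_1$, such that $\ch E(\pi)=\ch\pi$. It has the following properties.
\begin{enumerate}
\item $E(\nu_\rho^t\pi)=\nu^tE(\pi)$ for $t\in\R$, and $E(\pi^h)=E(\pi)^h$.
\item The lattices of subrepresentations of $\pi_1\times\dots\times\pi_m$ and of $E(\pi_1)\times\dots\times E(\pi_m)$ are isomorphic, and their irreducible subquotients correspond under $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{end}, $\Hom(\cdot,Q_L)$ is an anti-equivalence from $\mathcal R_L$ onto the category of finite dimensional $\H_L/\I\H_L$-modules. We have $Q_G=\Ind_{\wt L}^{\wt G}Q_L$, and the action of $\H_L$ on $Q_G$ is induced from its action on $Q_L$. By Frobenius reciprocity, the Jacquet functor $\mathcal R_G\to\mathcal R_L$ therefore corresponds to restriction from $\H_G$ to $\H_L$. Every object of $\mathcal R_L$ embeds in a power of $Q_L$, so induction maps $\mathcal R_L$ into $\mathcal R_G$. It is right adjoint to the Jacquet functor.

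All of this applies also to $GL(k,F)$ and the trivial character, with the same algebras $\H_L/\I\H_L$. Composing, we get equivalences $\mathcal E_L$ from the categories $\mathcal R_L$ onto their linear counterparts. They commute with Jacquet functors, and hence with induction. By \eqref{frob} they preserve $V(\pi)$.

By (M1), each class of $\wt G$ supported on $X_\rho$ has exactly one member whose cuspidal support is of the form $\sigma_\lambda$ with $\lambda\in\R^k$. Letting $k$ and $\Lambda$ vary, we obtain $E$ from $\mathcal E_G$. It is unique by (L5).

For (2), choose a representation $\tau$ of $\wt L$ with components $\pi_j$ and with cuspidal support of the form $\sigma_\lambda$. By (M2), the weight multiplicities of $V(\tau)$ are the products of those of the $\ch\pi_j$. Now (L5) gives $\mathcal E_L(\tau)=E(\pi_1)\otimes\dots\otimes E(\pi_m)$, and (2) follows by inducing.

For (1), twisting translates $\ch$. By Casselman's pairing,
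$$\ch\pi^h(\lambda_1,\dots,\lambda_k)=\ch\pi(-\lambda_k,\dots,-\lambda_1).$$
Both rules are the same on the cover and on the linear group.
\end{proof}

In particular $E$ extends to an isomorphism between the corresponding subrings of $\wt R$ and $R$. The classes $\delta_\rho(a)$ and $u_\rho(a,b)$ of the introduction are well defined, and $E$ sends them to $\delta(a)$ and $u(a,b)$.

\section{Key proposition}

We now prove Proposition \ref{key-intro}. Let $\gamma$ be supported on $X_\rho$, and write $E(\gamma)=L(\mathfrak m)$. Since $E(\gamma)$ is Hermitian, $\mathfrak m$ is a sum of singletons $(\delta(a))$ and of pairs $(\nu^x\delta(a),\nu^{-x}\delta(a))$ with $x>0$.

Denote by $[a,b;t]$ the multiset with $L([a,b;t])=\nu^tu(a,b)$. It is empty if $b=0$. A singleton is $[a,1;0]$. For a pair, write $x=b/2+t$ with an integer $b\geq0$ and $0\leq t<1/2$. If $t=0$, then
$$(\nu^x\delta(a),\nu^{-x}\delta(a))+[a,b-1;0]=[a,b+1;0].$$
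If $t>0$, then
$$(\nu^x\delta(a),\nu^{-x}\delta(a))+[a,b;\tfrac12-t]+[a,b;t-\tfrac12]=[a,b+1;t]+[a,b+1;-t].$$
Add these identities and use (L1) and (L3). We get products $\beta=L(\mathfrak n)$ and $\beta'=L(\mathfrak n+\mathfrak m)$ of elements of $B_1$. By (L3), $\beta'$ is a subquotient of $\beta\times E(\gamma)$.

Suppose that $\beta\times E(\gamma)$ is irreducible. Then $\beta\times E(\gamma)=\beta'$ in the factorial ring $R$. Both $\beta$ and $\beta'$ are products of primes $\nu^tu(a,b)$ with $|t|<1/2$, and both multisets of primes are invariant under $t\mapsto-t$. After cancelling, $E(\gamma)$ is a product of the same kind. Hence $\gamma$ is a product of elements of $B$, contrary to the hypothesis.

So $\beta\times E(\gamma)$ has length at least two. On the other hand, $\beta\times\beta$ is irreducible by (L1). By (L4), $\beta\times E(\gamma)$ has exactly one irreducible subrepresentation. Proposition \ref{E} shows that $\tau=E^{-1}(\beta)$ has the required properties. \qed

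\section{Proof of the main result}

We first show that the elements of $B$ are unitarizable.

\begin{lemma}\label{cs}
Suppose that $u=u_\rho(a,b)$ is unitarizable. Then $\Pi_t=\nu_\rho^tu\times\nu_\rho^{-t}u$ is unitarizable for $0\leq t<1/2$, and so is every irreducible subquotient of $\Pi_{1/2}$.
\end{lemma}

\begin{proof}
We realize the family by twisting one representation with components $u,u$. Then $\Pi_0$ is unitarizable by \eqref{comp}. For $0\leq t<1/2$, the representation $\Pi_t$ is irreducible and Hermitian, by (L1) and Proposition \ref{E}.

Fix a small compact open subgroup $K$ with $\Pi_0^K\neq0$. The spaces $\Pi_t^K$ are all identified with one finite dimensional space, on which the Hecke operators depend continuously on $t$. For $t<1/2$ the invariant Hermitian forms on it make up a real line, whose non-zero elements are non-degenerate. This line is the solution space of a continuous system of linear equations, and its dimension is constant, so it varies continuously. The forms are definite at $t=0$, and therefore for all $t<1/2$.

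Now let $t\to1/2$, and write the Hecke operators in orthonormal bases. They are bounded by their $L^1$-norms, so along a subsequence they all converge. The limit is a $*$-representation of the Hecke algebra with the same character as $\Pi_{1/2}^K$. So every composition factor of $\Pi_{1/2}^K$ is unitarizable. As $K$ is arbitrarily small, the lemma follows.
\end{proof}

\begin{lemma}\label{speh}
Every $u_\rho(a,b)$ is unitarizable.
\end{lemma}

\begin{proof}
We use induction on $a+b$, starting from $u_\rho(1,1)=\rho$. Suppose that $b\geq2$, and apply Lemma \ref{cs} to $u_\rho(a,b-1)$. By (L1), (L2) and Proposition \ref{E}, the product $u_\rho(a,b)\times u_\rho(a,b-2)$ is an irreducible subquotient of $\Pi_{1/2}$. So it is unitarizable. Its factors are Hermitian, and Lemma \ref{red} applies. If $b=1$ and $a\geq2$, argue in the same way with $u_\rho(a-1,b)$ and the other term of (L2).
\end{proof}

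\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lines} it is enough to consider classes supported on one line $X_\rho$. By (L1) and Proposition \ref{E}, products of elements of $B$ are irreducible, and distinct multisets give distinct classes. These products are unitarizable by Lemmas \ref{cs} and \ref{speh} and by \eqref{comp}.

Let $\gamma$ be a unitarizable class which is not such a product. It is Hermitian, so we can choose $\tau$ as in Proposition \ref{key-intro}. We have just seen that $\tau$ is unitarizable. Hence $\tau\times\gamma$ is unitarizable, and therefore semisimple. As its length is at least two, it has at least two irreducible subrepresentations. This contradicts Proposition \ref{key-intro}.
\end{proof}

Corollary \ref{irr} follows. Indeed, by \eqref{comp} and the theorem, the components of the inducing representation are products of elements of $B$. By (M2), the induced representation is again such a product.

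\section{The metaplectic lifting}

The correspondence of Flicker and Kazhdan \cite{FK} attaches a class to each essentially square integrable representation of $G_r$ whose central character is trivial on $\mu_n$. Sending the other generators of $R$ to zero, we get a ring homomorphism $\mathcal L:R\to\wt R$.

Zou \cite{Zo1} describes the correspondence in terms of segments. For each unitarizable cuspidal representation $\rho$ of a linear group there are an integer $m\geq1$ and a unitarizable cuspidal class $\rho'$ such that, for $t\in\R$,
\begin{equation}\label{Lform}
\mathcal L(\nu^t\delta_\rho(l))=
\begin{cases}\nu_{\rho'}^{t/m}\delta_{\rho'}(l/m)&\text{if }m\mid l,\\0&\text{otherwise.}\end{cases}
\end{equation}
Here $m$ is the order of the restriction to $\mu_n$ of the central character of $\rho$.

We use nothing about $\mathcal L$ except \eqref{Lform}. Its existence, and its interpretation as a lifting of characters, are quoted from \cite{FK,Zo1}. They are subject to the hypotheses made there, which include $\operatorname{char}F=0$.

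\begin{theorem}\label{lift}
Let $\mathcal L:R\to\wt R$ be a ring homomorphism satisfying \eqref{Lform}, and let $\pi$ be an irreducible unitarizable representation of $G_r$. Then $\mathcal L(\pi)$ is zero or, up to sign, a unitarizable class.
\end{theorem}

\begin{proof}
The computation is the one used for inner forms in \cite{T4,Ba1}. Put $D(l,t)=\nu^t\delta_\rho(l)$, with $D(0,t)=1$ and $D(l,t)=0$ for $l<0$. By \cite{T2},
\begin{equation}\label{det}
\nu^tu_\rho(a,b)=\det\Big(D\big(a+j-i,\ t+\tfrac{i+j-b-1}{2}\big)\Big)_{1\leq i,j\leq b}.
\end{equation}
By Proposition \ref{E}, the same formula holds in $\wt R$, with $\rho'$ and $\nu_{\rho'}$ in place of $\rho$ and $\nu$.

Apply $\mathcal L$ to \eqref{det}. The entry $(i,j)$ becomes zero unless $j\equiv i-a\pmod m$. So the matrix splits into blocks, according to the residue of $i$. The determinant vanishes unless all the blocks are square.

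Consider a square block of size $b'\geq1$. Its row indices and its column indices form progressions of step $m$. Let $\bar\imath$ and $\bar\jmath$ be their means. By \eqref{det} for $\rho'$, the determinant of the block is $\nu_{\rho'}^{t'}u_{\rho'}(a',b')$, where
$$ma'=a+\bar\jmath-\bar\imath,\qquad mt'=t+\tfrac12(\bar\imath+\bar\jmath-b-1).$$
The progressions are maximal in $\{1,\dots,b\}$, so $\bar\imath$ and $\bar\jmath$ lie within $(m-1)/2$ of $(b+1)/2$. Hence $a'\geq0$, and a block with $a'=0$ contributes $1$. Moreover, $|t|<1/2$ implies $|t'|<1/2$.

The reflection $(i,j)\mapsto(b+1-j,b+1-i)$ takes the blocks for $t$ to the blocks for $-t$. It preserves $a'$ and $b'$, and changes the sign of $t'$. Therefore the images of $u_\rho(a,b)$ and of $\nu^tu_\rho(a,b)\times\nu^{-t}u_\rho(a,b)$, for $0<t<1/2$, are zero or, up to sign, products of elements of $B$. By \cite{T1}, $\pi$ is a product of representations of these two kinds. Theorem \ref{main} completes the proof.
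\end{proof}

\section{The case of other covers}

Let $r\geq2$, and suppose in this section that the characteristic of $F$ does not divide $r$. Let $H$ be $GL(r,F)$ or $SL(r,F)$. Let $\widehat H$ be any topological central extension of $H$ by a finite group $C$. This includes all Brylinski--Deligne covers of $H$. We consider the irreducible representations on which $C$ acts by a character $\epsilon'$, which we may assume to be faithful.

By Moore's theorem \cite{Mo}, the universal topological central extension of $SL(r,F)$ has as kernel the group of roots of unity in $F$. Its quotient of degree $n$ is the preimage $\wt S$ of $SL(r,F)$ in $\wt G_r$. So for a suitable $n$ there is a continuous homomorphism $\iota:\wt S\to\widehat H$ which lifts the inclusion $SL(r,F)\subset H$ and is injective on $\mu_n$. Take $\epsilon=\epsilon'\circ\iota$.

\begin{theorem}
An irreducible representation $\pi$ of $\widehat H$ on which $C$ acts by $\epsilon'$ is unitarizable if and only if both of the following hold.
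\begin{enumerate}
\item Its central character is unitary.
\item The representation $\pi\circ\iota$ has an irreducible constituent in common with the restriction to $\wt S$ of a product of elements of $B$.
\end{enumerate}
\end{theorem}

\begin{proof}
Commutators of lifts of scalar matrices with elements of $\widehat H$ define a continuous pairing with values in $C$. It is trivial on the perfect group $SL(r,F)$. So the center $Z$ of $\widehat H$ maps onto an open subgroup of finite index in the center of $H$. By the assumption on the characteristic, $Z\,\iota(\wt S)$ is an open normal subgroup of finite index in $\widehat H$. Hence $\pi\circ\iota$ is a finite sum of irreducible representations. Moreover, $\pi$ is unitarizable if and only if (1) holds and one of these summands is unitarizable.

The same argument applies to $\wt G_r$. Conversely, an irreducible unitarizable representation of $\wt S$ extends to the product of $\wt S$ with the center of $\wt G_r$, with a unitary central character. Inducing from this subgroup of finite index, we see that it occurs in an irreducible unitarizable representation of $\wt G_r$. So the irreducible unitarizable genuine representations of $\wt S$ are exactly the constituents of the representations in Theorem \ref{main}.
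\end{proof}

Corollary \ref{irr} does not extend to these groups, since it already fails for $SL(2,F)$.

\begin{thebibliography}{KKKO}

\bibitem[AH]{AH} J. Adams and J.-S. Huang, \emph{Kazhdan--Patterson lifting for $GL(n,\R)$}, Duke Math. J. 89 (1997).

\bibitem[AM]{AM} H. Atobe and A. M\'inguez, \emph{Unitary dual of $p$-adic split $SO_{2n+1}$ and $Sp_{2n}$: the good parity case (and slightly beyond)}, arXiv:2505.09991.

\bibitem[Ba1]{Ba1} A. I. Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, Invent. Math. 172 (2008).

\bibitem[Ba2]{Ba2} A. I. Badulescu, \emph{On $p$-adic Speh representations}, Bull. Soc. Math. France 142 (2014).

\bibitem[BJ]{BJ} D. Ban and C. Jantzen, \emph{The Langlands quotient theorem for finite central extensions of $p$-adic groups}, Glas. Mat. 48 (2013).

\bibitem[BC]{BC} D. Barbasch and D. Ciubotaru, \emph{Unitary equivalences for reductive $p$-adic groups}, Amer. J. Math. 135 (2013).

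\bibitem[Be]{Be} J. Bernstein, \emph{$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$ (non-archimedean case)}, Lecture Notes in Math. 1041, Springer, 1984.

\bibitem[FK]{FK} Y. Flicker and D. Kazhdan, \emph{Metaplectic correspondence}, Publ. Math. IH\'ES 64 (1986).

\bibitem[He]{He} V. Heiermann, \emph{Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un groupe r\'eductif $p$-adique: le cas des groupes classiques}, Selecta Math. 17 (2011).

\bibitem[Hu]{Hu} J.-S. Huang, \emph{The unitary dual of the universal covering group of $GL(n,\R)$}, Duke Math. J. 61 (1990).

\bibitem[KKKO]{KKKO} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. 151 (2015).

\bibitem[KLZ]{KLZ} E. Kaplan, E. Lapid and J. Zou, \emph{Classification of irreducible representations of metaplectic covers of the general linear group over a non-archimedean local field}, Represent. Theory 27 (2023).

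\bibitem[KP1]{KP1} D. Kazhdan and S. J. Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).

\bibitem[KP2]{KP2} D. Kazhdan and S. J. Patterson, \emph{Towards a generalized Shimura correspondence}, Adv. Math. 60 (1986).

\bibitem[LM1]{LM1} E. Lapid and A. M\'inguez, \emph{On parabolic induction on inner forms of the general linear group over a non-archimedean local field}, Selecta Math. 22 (2016).

\bibitem[LM2]{LM2} E. Lapid and A. M\'inguez, \emph{Geometric conditions for $\square$-irreducibility of certain representations of the general linear group over a non-archimedean local field}, Adv. Math. 339 (2018).

\bibitem[Li]{Li} W.-W. Li, \emph{La formule des traces pour les rev\^etements de groupes r\'eductifs connexes. II. Analyse harmonique locale}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[Lu]{Lu} G. Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).

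\bibitem[Mo]{Mo} C. C. Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).

\bibitem[Sa]{Sa} G. Savin, \emph{Local Shimura correspondence}, Math. Ann. 280 (1988).

\bibitem[So]{So} M. Solleveld, \emph{Endomorphism algebras and Hecke algebras for reductive $p$-adic groups}, J. Algebra 606 (2022).

\bibitem[T1]{T1} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-archimedean case)}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).

\bibitem[T2]{T2} M. Tadi\'c, \emph{On characters of irreducible unitary representations of general linear groups}, Abh. Math. Sem. Univ. Hamburg 65 (1995).

\bibitem[T3]{T3} M. Tadi\'c, \emph{Correspondence on characters of irreducible unitary representations of $GL(n,\C)$}, Math. Ann. 305 (1996).

\bibitem[T4]{T4} M. Tadi\'c, \emph{Representation theory of $GL(n)$ over a $p$-adic division algebra and unitarity in the Jacquet--Langlands correspondence}, Pacific J. Math. 223 (2006).

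\bibitem[T5]{T5} M. Tadi\'c, \emph{On unitarizability in the case of classical $p$-adic groups}, arXiv preprint, September 2017.

\bibitem[Ze]{Ze} A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup\'er. 13 (1980).

\bibitem[Zo1]{Zo1} J. Zou, \emph{Local metaplectic correspondence and applications}, Math. Z. 305 (2023).

\bibitem[Zo2]{Zo2} J. Zou, \emph{Simple type theory for metaplectic covers of $GL(r)$ over a non-archimedean local field}, preprint, 2023.

\end{thebibliography}

\end{document}
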